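\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\Es}{\mathrm{Es}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\esc}{\mathrm{esc}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
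\title[]{Exceptional times for the connectivity of the dynamical uniform spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform spanning forest of $\ZZ^d$ is a single tree when $d\le4$ and has infinitely many trees when $d\ge5$. For $d\ge3$, the interlacement Aldous--Broder algorithm equips it with a stationary dynamics, and Hutchcroft asked whether the forest is disconnected at some exceptional times when $d=3,4$, and connected at some exceptional times when $d\ge5$. We answer both questions in every dimension. The disconnection times have Hausdorff dimension $\beta-1>0$ for $d=3$, where $\beta$ is the growth exponent of loop-erased random walk, and dimension $1$ for $d=4$. Connection times exist for $d=5$ and $d=6$, and have dimensions $1/2$ and $0$. For $d\ge7$, there are infinitely many trees at all times.
\end{abstract}
\maketitle
\tableofcontents

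\section{Introduction}

The uniform spanning forest (USF) of $\ZZ^d$ is the weak limit of the uniform spanning trees of large boxes. Pemantle \cite{Pem91} constructed it and discovered that its connectivity depends on the dimension: almost surely, it is one tree for $d\le4$ and consists of infinitely many trees for $d\ge5$. Wilson's algorithm \cite{Wil96,BLPS01} explains this transition. The branches of the forest are loop-erased random walks, and a random walk is certain to hit an independent loop-erased walk exactly when $d\le4$.

When a random structure is the equilibrium of a dynamics, an almost sure property holds at almost every time, but it may fail on a random null set of \emph{exceptional times}. The best known example is critical planar percolation, where infinite clusters appear at such times \cite{HPS97,SS10,GPS10}. For the USF in $d\ge3$, a natural dynamics was found by Hutchcroft \cite{Hut18}. He showed that the Aldous--Broder algorithm \cite{Ald90,Bro89} extends to infinite volume if the random walk is replaced by Sznitman's interlacement process \cite{Szn10}, a Poisson collection of bi-infinite walks with real arrival times. Each vertex is attached to the edge by which it is first entered after time $t$. This gives a stationary process $(F_t)_{t\in\RR}$ in which each $F_t$ is a USF. In the closing section of \cite{Hut18}, exceptional times for the number of ends are analysed and the following two questions are raised.

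\begin{question}\label{que:low}
For $d=3,4$, are there times at which $F_t$ is disconnected?
\end{question}

\begin{question}\label{que:high}
For $d\ge5$, are there times at which $F_t$ is connected?
\end{question}

We know of no earlier answer to either question in any dimension. Our approach to the first has a parallel in the work of Bhatia \cite{Bha25} on bigeodesics in dynamical last passage percolation. There, the second moment of the time spent in a rare configuration is reduced to a time-integrated overlap of paths, and this integral is then bounded by a quantity involving a single time. A similar overlap appears for the forest; see Section \ref{sec:motivation}.

\subsection{Main results}
Write
\[
\scD=\{t\in\RR: F_t\text{ is disconnected}\},\qquad \scC=\{t\in\RR: F_t\text{ is connected}\},
\]
and let $\dim$ denote Hausdorff dimension. Let $\beta$ be the growth exponent of loop-erased random walk on $\ZZ^3$, so that the loop-erasure of a walk run to distance $n$ has expected length $n^{\beta+o(1)}$. This exponent exists \cite{Shi18} and lies in $(1,5/3]$ \cite{Law99}. Numerically, $\beta\approx1.624$ \cite{Wil10}.

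\begin{theorem}\label{thm:low}
Almost surely, $\dim\scD=\beta-1>0$ if $d=3$, and $\dim\scD=1$ if $d=4$. In particular, in both dimensions there are times at which $F_t$ is disconnected.
\end{theorem}

The answer to Question \ref{que:high} depends on $d$, and it changes at a dimension which plays no role in the static dichotomy.

\begin{theorem}\label{thm:high}
The following statements hold almost surely.
\begin{enumerate}
\item If $d\in\{5,6\}$, then $\scC$ contains a dense $G_\delta$ subset of $\RR$. Further, $\dim\scC=1/2$ for $d=5$ and $\dim\scC=0$ for $d=6$.
\item If $d\ge7$, then $F_t$ has infinitely many components for every $t\in\RR$.
\end{enumerate}
\end{theorem}

Thus, for $d=5,6$, the forest has infinitely many trees at a Lebesgue-typical time, and only one at a Baire-typical time.

\paragraph{\textbf{Notational comments}} Throughout, $d\ge3$ and $B_r=\{v\in\ZZ^d:|v|<r\}$, where $|\cdot|$ is the Euclidean norm. Under $P_v$, the process $S$ is a simple random walk from $v$. Its exit time from a set $D$ is $\sigma_D$, and $\sigma_r=\sigma_{B_r}$. We write $\LE$ for chronological loop-erasure, and often identify a path with its set of vertices. The positive constants $c,C$ may change from line to line. They may depend on $d$ and on the exponents $\eps,s$ fixed below, but never on the size $R$ of the system.

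\section{Model definitions and background}

\subsection{Parent maps and Wilson's algorithm}
A \emph{parent map} on $D\subseteq\ZZ^d$ assigns to each $v\in D$ a neighbour $F(v)\in\ZZ^d$. The path of $v$ is $\gamma^v=(v,F(v),F(F(v)),\dots)$, stopped if it leaves $D$. The map is \emph{acyclic} if all these paths are self-avoiding, in which case the edges $\{v,F(v)\}$ form a forest. When $D=\ZZ^d$, we write $x\sim y$ if $\gamma^x$ and $\gamma^y$ meet. This happens exactly when $x$ and $y$ lie in the same tree.

For finite $D$, a uniformly chosen acyclic parent map is the uniform spanning tree of $D$ with wired boundary. By Wilson's algorithm \cite{Wil96}, $\gamma^x$ has the law of $\LE(S[0,\sigma_D])$ under $P_x$. Given $\gamma^x$, the path $\gamma^y$ is obtained by running an independent walk from $y$ until it hits $\gamma^x$ or leaves $D$, erasing its loops, and continuing along $\gamma^x$ if that path was hit. The same description, with $\sigma_D=\infty$, holds for the USF of $\ZZ^d$ oriented towards infinity \cite{BLPS01}.

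\subsection{The interlacement Aldous--Broder dynamics}
A \emph{trajectory} is a bi-infinite nearest-neighbour path $W$ which visits each vertex finitely often, taken modulo shifts of its index. The interlacement measure $Q$ on trajectories \cite{Szn10} is characterised as follows. For finite $K\subset\ZZ^d$, index each trajectory hitting $K$ so that its first visit to $K$ is at step $0$, and write $S^\pm_i=W_{\pm i}$ for $i\ge0$. Then
\begin{equation}\label{eq:Q}
Q(\,\cdot\,;\,W\text{ hits }K)=\sum_{a\in K}(P_a\otimes P_a)\big(\,\cdot\,;\,S^-[1,\infty)\cap K=\emptyset\big).
\end{equation}
The total mass of \eqref{eq:Q} is the capacity $\capa(K)=\sum_{a\in K}\esc_K(a)\le|K|$, where $\esc_K(a)=P_a(S[1,\infty)\cap K=\emptyset)$.

Let $\cI$ be a Poisson process of pairs $(W,t)$ with intensity $Q\otimes dt$. We say that $W$ \emph{arrives} at time $t$. Let $\tau_t(v)$ be the first time in $[t,\infty)$ at which a trajectory hitting $v$ arrives, and let $F_t(v)$ be the vertex which this trajectory visits just before its first visit to $v$. Passing from $v$ to $F_t(v)$ either decreases $\tau_t$, or preserves it and decreases the step of first visit. Hence $F_t$ is acyclic for all $t$. By \cite[Theorem 1.1]{Hut18}, each $F_t$ is distributed as the oriented USF. (The normalisation of $Q$ only fixes the unit of time.) We denote the paths of $F_t$ by $\gamma^v_t$.

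Let $\cV[s,t)$ be the set of vertices hit by the trajectories arriving in $[s,t)$. For a parent map $F$, let $W\odot F$ be obtained by giving each vertex of $W$ its first-entry parent along $W$, and leaving $F$ unchanged elsewhere. The following properties are immediate from the construction.
\begin{itemize}
\item[(P1)] The process $(F_t)$ is stationary, and $F_t$ depends only on the arrivals in $[t,\infty)$.
\item[(P2)] For $s<t$, we have $F_s=F_t$ outside $\cV[s,t)$. The path $\gamma^v_s$ agrees with $\gamma^v_t$ up to its first vertex in $\cV[s,t)$. From that vertex on, it is determined by the arrivals in $[s,t)$.
\item[(P3)] For finite $K$, we have $\PP(\cV[s,t)\cap K=\emptyset)\le e^{-(t-s)\capa(K)}$, with equality on $\ZZ^d$.
\item[(P4)] For finite $K$, the restriction $F_t|_K$, run with $t$ decreasing, is a right-continuous Markov chain on a finite set. It is updated by $F\mapsto W\odot F$ whenever a trajectory $W$ hitting $K$ arrives.
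\end{itemize}

We also need a finite-volume version. Let $Q_R$ be the measure on excursions which start with a step from $B_R^c$ into $B_R$, each such step having mass $1/(2d)$, and continue as a simple random walk until they leave $B_R$. Replacing $Q$ by $Q_R$ defines parent maps $F^R_t$ on $B_R$. The excursions arriving after $t$ concatenate to a random walk on the wired ball. By the Aldous--Broder theorem, $F_t^R$ is therefore a uniform acyclic parent map. By reversibility, $Q_R$ satisfies \eqref{eq:Q} for $K\subseteq B_R$, with both walks stopped at $\sigma_R$. In particular, $Q_R(W\text{ hits }K)\ge\capa(K)$, and (P1)--(P4) hold for $F^R$.

\begin{lemma}\label{lem:TV}
For finite $K$, the law of $(F^R_t|_K)_{t\in[0,1]}$ converges in total variation to that of $(F_t|_K)_{t\in[0,1]}$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Mark each trajectory hitting $K$ by the set of vertices of $K$ that it visits, together with their first-entry parents. There are finitely many marks. By \eqref{eq:Q} and transience, the $Q_R$-mass of each mark converges to its $Q$-mass. So the marked Poisson processes converge in total variation on each interval $[0,T]$. They determine the restricted forests on $[0,1]$ if every vertex of $K$ is hit during $[1,T]$. By (P3), this fails with probability tending to $0$ as $T\to\infty$, uniformly in $R$.
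\end{proof}

\subsection{Overlaps and exceptional times}\label{sec:motivation}
The standard route to exceptional times is to bound the second moment of the time spent in a finite approximation to the rare event \cite{HPS97,SS10}. This requires two-time estimates, which in planar percolation were obtained by Fourier analysis \cite{SS10,GPS10}. The idea of \cite{Bha25} is that only the \emph{integral} of the two-time correlation is needed, and that this integral can be read off at one time. In last passage percolation, the correlation is expressed through the overlap of the geodesics at times $0$ and $t$. A dynamical Russo--Margulis formula then bounds the integrated overlap by a static covariance.

Our dynamics does not resample independent local weights, and we do not use that formula. Its role is played by the arrival times. The length of time for which an initial segment of $\gamma^v_0$ is left untouched, and hence shared with $\gamma^v_t$, is the minimum of $\tau_0$ along the segment. So the integrated overlap is again a one-time quantity. Lemma \ref{lem:twotoone} turns this observation into a second moment bound.

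\section{Random walk preliminaries}

\subsection{Hitting estimates}
We use the following standard facts \cite{LL10}. The transition probabilities satisfy $p_k(x,y)\le C(1+k)^{-d/2}$, and the Green function satisfies $G(x,y)\asymp(1+|x-y|)^{2-d}$. We have $\capa(B_r)\le Cr^{d-2}$. A walk from $v$ hits $B_r$ with probability at most $C(r/|v|)^{d-2}$, and avoids it with probability at least $c$ if $|v|\ge3r$. The Harnack inequality states that $\varphi(v)\le C\varphi(0)$ for $v\in B_{4r}$, whenever $\varphi\ge0$ is harmonic in $B_{7r}$.

\begin{lemma}\label{lem:cap}
Call a finite set $A$ \emph{$M$-sparse} if $\sum_{a'\in A}G(a,a')\le M$ for all $a\in A$.
\begin{enumerate}
\item If $A$ and $A'$ are $M$-sparse, then $Q(W\text{ hits both }A\text{ and }A')\ge M^{-2}\sum_{a\in A,\,a'\in A'}G(a,a')$.
\item A path which reaches $\ell^1$-distance $n\ge2$ from its starting point has capacity at least $cn/\log n$.
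\end{enumerate}
\end{lemma}
\begin{proof}
If $A$ is $M$-sparse, the strong Markov property gives $\sum_{a\in A}G(v,a)\le MP_v(S\text{ hits }A)$. Recall also the last exit decomposition $P_v(S\text{ hits }A)=\sum_{a\in A}G(v,a)\esc_A(a)$. By \eqref{eq:Q}, the mass in (1) is at least
\[
\sum_{a\in A}\esc_A(a)P_a(S\text{ hits }A')\ge\frac1M\sum_{a'\in A'}P_{a'}(S\text{ hits }A)\ge\frac1{M^2}\sum_{a\in A,\,a'\in A'}G(a,a').
\]
Summing the last exit decomposition over $v\in A$ gives $|A|\le M\capa(A)$. For (2), choose one vertex of the path at each $\ell^1$-distance $1,\dots,n$ from its starting point. These form a $(C\log n)$-sparse set.
\end{proof}

\subsection{The terminal part of a loop-erased walk}
Let $D$ be finite, and let $G_D$ be the Green function of the walk killed on leaving $D$. For $V=\{v_1,\dots,v_k\}\subseteq D$, put $\Phi_D(V)=\prod_{i=1}^kG_{D\setminus\{v_1,\dots,v_{i-1}\}}(v_i,v_i)$. This does not depend on the ordering of $V$, and it is increasing in $D$. An \emph{exit path} of $D$ is a self-avoiding path $\omega=(\omega_0,\dots,\omega_k)$ with $\omega^\circ:=\{\omega_0,\dots,\omega_{k-1}\}\subseteq D$ and $\omega_k\notin D$. Its probability is (see \cite{Law99} or \cite[Chapter 9]{LL10})
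\[
w_D(\omega):=P_{\omega_0}(\LE(S[0,\sigma_D])=\omega)=(2d)^{-k}\Phi_D(\omega^\circ).
\]
Write $H_D(z,u)=P_z(S_{\sigma_D}=u)$.

\begin{lemma}\label{lem:terminal}
Let $\omega$ be an exit path of $D$ starting at $u\in D$, and let $z\in D\setminus\omega^\circ$. Then
\[
P_z(\LE(S[0,\sigma_D])\text{ ends with }\omega)=w_D(\omega)H_{D\setminus\omega^\circ}(z,u).
\]
Given this event, the part of the path up to $u$ is the loop-erasure of a walk from $z$ conditioned to exit $D\setminus\omega^\circ$ at $u$.
\end{lemma}
\begin{proof}
The possible initial parts are the exit paths $\lambda$ of $D\setminus\omega^\circ$ from $z$ to $u$. Listing the vertices of $\omega^\circ$ first in $\Phi_D$ shows that the concatenation has probability $w_D(\omega)w_{D\setminus\omega^\circ}(\lambda)$.
\end{proof}

\subsection{Escape probabilities}\label{sec:escape}
Let $S,S'$ be independent walks from $0$, and let $\gamma=\LE(S[0,\sigma_R])$. For $2\le r\le R$, let $\omega^{(r)}$ be the part of $\gamma$ starting from its last vertex in $B_r$. For $r>R$, put $\omega^{(r)}=\emptyset$. Note that $\omega^{(r)}$ avoids $B_{r-1}$. Define
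\[
e_R(r)=\PP\big(S'[0,\sigma'_R)\cap\omega^{(r)}=\emptyset\big),\qquad \Es(R)=\PP\big(S'[1,\sigma_R']\cap\gamma=\emptyset\big).
\]
The function $e_R$ is non-decreasing and equals $1$ beyond $R$. Also, $e_R(2)\ge\Es(R)$.

\begin{proposition}[{\cite[Sections 6.2 and 7.2]{Shi18}}]\label{prop:shi}
Let $d=3$. Then:
\begin{enumerate}
\item $\Es(n)=n^{\beta-2+o(1)}$;
\item $e_R(r)\le C\,\Es(R)/\Es(r)$ for $2\le r\le R$;
\item $\PP\big(S'[1,\sigma'_n]\cap\LE(S[0,\infty))=\emptyset\big)\le C\,\Es(n)$.
\end{enumerate}
\end{proposition}

Item (2) is one half of the relation $\Es(R)\asymp\Es(r)\Es(r,R)$ of \cite{Shi18}. The event defining $\Es(r,R)$ there also requires the two exit points to be distinct. They coincide with probability $O(R^{-2})$, which is negligible by (1).

\section{Outline of the proofs}
The discussion in this section is heuristic and is not used later.

\subsection{Disconnection in low dimensions}
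Put
\begin{equation}\label{eq:alpha}
\alpha=2-\beta\ \text{ if }d=3,\qquad\alpha=0\ \text{ if }d=4.
\end{equation}
The paths of two nearby vertices stay disjoint up to distance $r$ with probability $r^{-\alpha+o(1)}$. A path of diameter $r$ has capacity at least $r^{1-o(1)}$, so it is overwritten within time $r^{-1+o(1)}$. Hence the paths at times $0$ and $t$ overlap at most up to distance about $1/t$. The correlation of the two separation events should then be at most $t^{-\alpha+o(1)}$, which gives dimension $1-\alpha$.

The difficulty is that these estimates are needed \emph{conditionally} on separation out to an arbitrarily large distance $R$. Two things must be ruled out. First, some initial segments might make separation much more likely than others. We exclude this by a Harnack argument. Second, the conditioning might prolong the overlap. To exclude this, we take the largest scale whose overlap lasts unusually long. The separation beyond this scale and the long survival within it are then caused by arrivals in disjoint time intervals.

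\subsection{Connection in high dimensions}
For $d\ge5$, two given vertices are joined by a path of length about $L$ with probability of order $L^{2-d/2}$. Such a path survives for time about $1/L$. So it appears about $L^{3-d/2}$ times per unit time, and the sum over dyadic $L$ converges exactly when $d\ge7$.

For $d\le6$, the trajectories which hit both $\gamma^x$ and $\gamma^y$ have infinite $Q$-mass, and any one of them merges the two paths. This is the same threshold as for two interlacement trajectories to be joined by a third \cite{PT11,RS12}. Since $x\sim y$ is witnessed by finitely many edges, it then holds on a dense open set of times, and Baire's theorem handles all pairs at once.

\section{Open questions}
Theorem \ref{thm:low} produces times with at least two trees, and says nothing about larger numbers.

\begin{question}
What is the largest number of components of $F_t$, over all $t$, when $d=3$? When $d=4$, are there times with infinitely many components?
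\end{question}

\begin{question}
For $d=6$, which gauge functions give $\scC$ positive Hausdorff measure?
\end{question}

\section{Proof of Theorem \ref{thm:low}}
In this section, $d\in\{3,4\}$ and $\alpha$ is as in \eqref{eq:alpha}. Until Section \ref{sec:completion}, we work with $F_t^R$ and omit the superscript. Two vertices $z,w\in B_R$ are \emph{separated} if $\gamma^z$ and $\gamma^w$ have no common vertex in $B_R$. For $v\in B_r$ and $r\le R$, let $\eta^v_r$ be the path $\gamma^v$ stopped at its first exit from $B_r$. It is an exit path of $B_r$, determined by $F|_{B_r}$.

We first state two static estimates, which are proved in Sections \ref{sec:static1} and \ref{sec:static2}.

\begin{proposition}\label{prop:decouple}
There is a constant $C$ such that, for all $2\le r\le R$ and $x,y\in B_r$, almost surely,
\[
\PP(x,y\text{ are separated}\mid\eta^x_r,\eta^y_r)\le Ce_R(8r).
\]
\end{proposition}

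\begin{proposition}\label{prop:regular}
For every $\eps\in(0,1)$, there are a power of two $r_0\ge2$ and a constant $C$ such that $e_R(r)\le Cr^{\alpha+\eps}e_R(r_0)$ for all $r,R\ge r_0$.
\end{proposition}

Fix $s\in(0,1-\alpha)$, and choose $\eps\in(0,1/2)$ so that
\begin{equation}\label{eq:eps}
\alpha+\eps<(1-\eps)(1-s).
\end{equation}
Take $r_0$ from Proposition \ref{prop:regular}. By Lemma \ref{lem:terminal}, the bound $H\le1$ and Wilson's algorithm,
\[
e_R(r_0)\le\sum_{u\in B_{r_0}\setminus\{0\}}\ \sum_{\omega:\,\omega_0=u}w_{B_R}(\omega)P_0(S[0,\sigma_R)\cap\omega=\emptyset)=\sum_{u\in B_{r_0}\setminus\{0\}}\PP(0,u\text{ are separated}).
\]
Hence there is a vertex $y\in B_{r_0}\setminus\{0\}$ such that, for infinitely many powers of two $R\ge r_0$,
\[
a_R:=\PP(0,y\text{ are separated})\ge e_R(r_0)/|B_{r_0}|.
\]
We fix this $y$ and only consider these $R$. Let $\Sep_t$ be the event that $0$ and $y$ are separated in $F_t$. Write $\eta_r(t)$ for the pair $(\eta^0_r,\eta^y_r)$ in $F_t$, and put $\cS=\{r_0,2r_0,4r_0,\dots,R\}$. The two propositions and the identity $e_R(2R)=1$ give, for $r\in\cS$ and $z,w\in B_r$,
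\begin{equation}\label{eq:static}
\PP(\Sep_t\mid\eta_r(t))\le Cr^{\alpha+\eps}a_R,\qquad\PP(z,w\text{ are separated})\le Cr^{\alpha+\eps}a_R,\qquad1\le CR^{\alpha+\eps}a_R.
\end{equation}

Our main task is the following second moment bound.

\begin{proposition}\label{prop:second}
We have $\int_0^1t^{-s}\,\PP(\Sep_0\cap\Sep_t)\,dt\le Ca_R^2$.
\end{proposition}

\subsection{The second moment in terms of overlaps}
For $r\in\cS$, define the \emph{lifetime}
\[
\ell_r=\max_{v\in\{0,y\}}\ \min_{u\in(\eta^v_r)^\circ}\tau_0(u),
\]
where the paths are those of $F_0$. It is non-increasing in $r$. We have $\ell_r\ge t$ exactly when one of the two sets $(\eta^v_r)^\circ$ avoids $\cV[0,t)$. By (P2), this condition is the same whether the paths are taken in $F_0$ or in $F_t$, and an untouched path is common to both forests. Thus $\ell_r$ is the time-integrated overlap at scale $r$.

\begin{lemma}\label{lem:twotoone}
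We have
\[
\int_0^1t^{-s}\,\PP(\Sep_0\cap\Sep_t)\,dt\le Ca_R^2\Big(1+\sum_{r\in\cS}r^{\alpha+\eps}\,\EE\big[(\ell_r\wedge1)^{1-s}\,\big|\,\Sep_0\big]\Big).
\]
\end{lemma}
\begin{proof}
Fix $t>0$ and set $\ell_{r_0/2}=\infty$. The events $J_r=\{\ell_r<t\le\ell_{r/2}\}$ for $r\in\cS$, together with $\{\ell_R\ge t\}$, partition the probability space. Let $\mathcal F_r$ be generated by $\eta_r(t)$ and the arrivals in $[0,t)$. By the remark preceding the lemma, $J_r\in\mathcal F_r$.

On $J_r$, both $\gamma^0_t$ and $\gamma^y_t$ meet $\cV[0,t)$ before leaving $B_r$. By (P2), the whole of $\gamma^0_0$ and $\gamma^y_0$ is then determined by $\eta_r(t)$ and the arrivals in $[0,t)$. Hence $\Sep_0\cap J_r\in\mathcal F_r$. Since $F_t$ is independent of those arrivals, \eqref{eq:static} gives
\[
\PP(\Sep_0\cap J_r\cap\Sep_t)=\EE\big[\ind_{\Sep_0\cap J_r}\PP(\Sep_t\mid\eta_r(t))\big]\le Cr^{\alpha+\eps}a_R\,\PP(\Sep_0,\ \ell_{r/2}\ge t).
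\]
On the remaining event $\{\ell_R\ge t\}$, we drop $\Sep_t$ and use the last bound in \eqref{eq:static}. Summing over $r$ yields
\[
\PP(\Sep_0\cap\Sep_t)\le Ca_R^2\Big(1+\sum_{r\in\cS}r^{\alpha+\eps}\,\PP(\ell_r\ge t\mid\Sep_0)\Big).
\]
Now multiply by $t^{-s}$ and integrate over $(0,1)$.
\end{proof}

\subsection{The lifetime under conditioning}

\begin{lemma}\label{lem:lifetime}
For $r\in\cS$, we have $\PP(\ell_r>r^{-1+\eps}\mid\Sep_0)\le C/r$.
\end{lemma}
\begin{proof}
Call $\rho\in\cS$ \emph{slow} if $\ell_\rho>\rho^{-1+\eps}$. Fix $\rho$ and write $h=\rho^{-1+\eps}$. We claim that
\begin{equation}\label{eq:slow}
\PP(\Sep_0,\ \rho\text{ is the largest slow scale})\le C\rho^{2d+2}e^{-c\rho^\eps/\log\rho}\,a_R.
\end{equation}
The lemma follows by summing over $\rho\ge r$.

Let $E$ be the event that one of the sets $(\eta^0_\rho)^\circ$, $(\eta^y_\rho)^\circ$ of the forest $F_h$ avoids $\cV[h/2,h)$. If $\rho$ is slow, then $E$ occurs. This event depends only on the arrivals in $[h/2,\infty)$. Conditioning on $F_h$, and using (P1), (P3) and Lemma \ref{lem:cap}(2), we get
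\[
\PP(E)\le Ce^{-ch\rho/\log\rho}=Ce^{-c\rho^\eps/\log\rho}.
\]
If $4\rho>R$, then \eqref{eq:slow} follows from this and the last bound in \eqref{eq:static}.

Suppose that $4\rho\le R$ and that $\rho$ is the largest slow scale. Then $\ell_{4\rho}\le(4\rho)^{-1+\eps}<h/2$, because $\eps<1/2$. So each of $\gamma^0_0$ and $\gamma^y_0$ contains a vertex of $B_{4\rho}\cap\cV[0,h/2)$. If $\Sep_0$ also holds, then so does the event
\[
E'=\{\text{two vertices of }B_{4\rho}\cap\cV[0,h/2)\text{ are separated in }F_0\}.
\]
By (P2), $E'$ depends only on the arrivals in $[0,h/2)$, and is therefore independent of $E$. A union bound and \eqref{eq:static} give $\PP(E')\le C\rho^{2d+2}a_R$. This proves \eqref{eq:slow}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
By Lemma \ref{lem:lifetime}, $\EE[(\ell_r\wedge1)^{1-s}\mid\Sep_0]\le Cr^{-(1-\eps)(1-s)}$. By \eqref{eq:eps}, the sum in Lemma \ref{lem:twotoone} is then dominated by a convergent geometric series.
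\end{proof}

\subsection{Static estimate 1: The proof of Proposition \ref{prop:decouple}}\label{sec:static1}
The Harnack inequality is used here in the manner of the decoupling estimates for a single loop-erased walk in \cite{Mas09,Shi18}.

\begin{proof}[Proof of Proposition \ref{prop:decouple}]
We may assume that $8r\le R$, and that the prescribed paths $\eta^x_r,\eta^y_r$ are disjoint. Let $z,w$ be their endpoints, and put $K=(\eta^x_r)^\circ\cup(\eta^y_r)^\circ\subseteq B_r$ and $D=B_R\setminus K$. Say that a path \emph{escapes} if it exits $D$ at a vertex outside $B_R$. Let $q_v$ be the probability that the walk from $v$ escapes.

Let $\PP_D$ be the uniform law on acyclic parent maps of $D$. The conditional law of $F|_D$ is $\PP_D$ conditioned on the event $\mathcal A$ that the map, extended to $K$ along the prescribed paths, is acyclic. If $\gamma^z$ and $\gamma^w$ both escape, then $\mathcal A$ holds. In Wilson's algorithm, this is the case whenever the two walks from $z$ and $w$ both escape. Hence $\PP_D(\mathcal A)\ge q_zq_w$.

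Further, $x$ and $y$ are separated exactly when $\gamma^z$ and $\gamma^w$ escape without meeting in $D$. In that case, the walk from $w$ avoids in particular the part of $\gamma^z$ which starts at its last vertex in $B_{8r}$. By Lemma \ref{lem:terminal}, the conditional probability of separation is therefore at most
\begin{equation}\label{eq:ratio}
\sum_\omega w_D(\omega)\,\frac{H_{D\setminus\omega^\circ}(z,\omega_0)}{q_z}\cdot\frac{P_w(S\text{ exits }D\setminus\omega^\circ\text{ outside }B_R)}{q_w},
\end{equation}
where $\omega$ ranges over the exit paths of $B_R$ whose only vertex in $B_{8r}$ is $\omega_0$.

Each such $\omega$ avoids $B_{7r}$. So the non-negative functions $H_{B_R\setminus\omega^\circ}(\cdot,\omega_0)$ and $\varphi_\omega(v):=P_v(S[0,\sigma_R)\cap\omega=\emptyset)$ are harmonic in $B_{7r}$. For $v\in\{z,w\}$, let $q'_v$ be the probability that the walk from $v$ leaves $B_{3r}$ before hitting $K$. Since $K\subseteq B_r$, we have $q_v\ge cq_v'$. The strong Markov property at $\sigma_{3r}$ and the Harnack inequality give
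\[
H_{D\setminus\omega^\circ}(z,\omega_0)\le Cq_z'H_{B_R\setminus\omega^\circ}(0,\omega_0),\qquad P_w(S\text{ exits }D\setminus\omega^\circ\text{ outside }B_R)\le Cq'_w\varphi_\omega(0).
\]
As $w_D\le w_{B_R}$, the sum \eqref{eq:ratio} is at most $C\sum_\omega w_{B_R}(\omega)H_{B_R\setminus\omega^\circ}(0,\omega_0)\varphi_\omega(0)$. By Lemma \ref{lem:terminal}, this equals $Ce_R(8r)$.
\end{proof}

\subsection{Static estimate 2: The proof of Proposition \ref{prop:regular}}\label{sec:static2}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
For $d=3$, take $r_0=2$ and recall that $e_R(2)\ge\Es(R)$. The claim follows from Proposition \ref{prop:shi}(1),(2) if $r\le R$, and from Proposition \ref{prop:shi}(1) if $r>R$.

Let $d=4$, and write $e=e_R$. Let $\iota_k(r)$ be the probability that two independent infinite walks from $0$ intersect in $B_{2^{k+1}r}\setminus B_{r/2}$. For fixed $k$, we have $\iota_k(r)\to0$ as $r\to\infty$. This follows from the invariance principle and transience, since two independent Brownian paths in $\RR^4$ meet only at their common starting point. Put $\delta_k(r)=\min(4^{-k},\iota_k(r))$. We claim that, for $2\le r\le R$,
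\begin{equation}\label{eq:recursion}
e(2r)-e(r)\le C\sum_{k\ge0}\delta_k(r)\,e(2^{k+3}r).
\end{equation}

In the notation of Section \ref{sec:escape}, let $\mu=(\omega^{(r)}\setminus\omega^{(2r)})\cap B_R$. Split it into $\mu_0=\mu\cap B_{2r}$ and $\mu_k=\mu\cap(B_{2^{k+1}r}\setminus B_{2^kr})$ for $k\ge1$. The left side of \eqref{eq:recursion} is the probability that $S'[0,\sigma'_R)$ avoids $\omega^{(2r)}$ and hits some $\mu_k$. Fix $k$, and write $\omega=\omega^{(2^{k+3}r)}\subseteq\omega^{(2r)}$. The function $\varphi_\omega$ from Section \ref{sec:static1} is harmonic in $B_{7\cdot2^kr}$, or is identically $1$ if $\omega=\emptyset$. By the strong Markov property at the hitting time of $\mu_k$ and the Harnack inequality,
\begin{equation}\label{eq:hitavoid}
\PP(S'[0,\sigma'_R)\text{ hits }\mu_k\text{ and avoids }\omega\mid\gamma)\le C\varphi_\omega(0)\,\PP(S'\text{ hits }\mu_k\mid\gamma).
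\end{equation}

Now condition on $\omega$. By Lemma \ref{lem:terminal}, the part of $\gamma$ up to $\omega_0$, which contains $\mu$, is the loop-erasure of a walk $\widetilde S$ conditioned to exit $B_R\setminus\omega^\circ$ at $\omega_0$. If $\omega=\emptyset$, we take $\widetilde S=S[0,\sigma_R]$ instead. The conditioned walk is the Doob transform by $H_{B_R\setminus\omega^\circ}(\cdot,\omega_0)$. Let $T$ be a stopping time at which the walk lies in $B_{2^{k+1}r}$ whenever $T<\infty$. The Harnack inequality shows that $T$ is finite for $\widetilde S$ with probability at most $CP_0(T<\infty)$.

We apply this twice. First, given $S'$, let $T$ be the hitting time of $S'[0,\infty)\cap(B_{2^{k+1}r}\setminus B_{r/2})$. Averaging over $S'$ gives $\PP(S'\text{ hits }\mu_k\mid\omega)\le C\iota_k(r)$. Second, if $k\ge1$ and $\mu_k\ne\emptyset$, then $\widetilde S$ returns to $B_{2r}$ after leaving $B_{2^kr}$. Taking $T$ to be this return time gives the bound $C4^{-k}$, which is trivial for $k=0$. So the expectation of \eqref{eq:hitavoid} is at most $C\delta_k(r)\EE[\varphi_\omega(0)]=C\delta_k(r)e(2^{k+3}r)$. This proves \eqref{eq:recursion}.

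By dominated convergence, $\sum_k2^k\delta_k(r)\to0$ as $r\to\infty$. Choose a power of two $r_0$, independent of $R$, such that $C\sum_k2^{k+2}\delta_k(r)\le1-2^{-\eps}$ for all $r\ge r_0$, where $C$ is the constant in \eqref{eq:recursion}. We show by downward induction that
\[
e(2r)\le2^\eps e(r)\quad\text{for all powers of two }r\ge r_0.
\]
This is clear for $r>R$. If it holds at all scales above $r$, then $e(2^{k+3}r)\le2^{k+2}e(2r)$. Hence \eqref{eq:recursion} gives $e(2r)-e(r)\le(1-2^{-\eps})e(2r)$, as required. Since $e$ is monotone, we conclude that $e(r)\le(2r/r_0)^\eps e(r_0)$ for all $r\ge r_0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:low}}\label{sec:completion}
We now restore the superscript $R$, so that $F_t$ is again the forest on $\ZZ^d$.

\begin{proof}[Proof of the lower bound]
The passage from a second moment bound to dimension follows \cite{SS10}. For a measure $\nu$ on $[0,1]$, write $I(\nu)=\iint|t-t'|^{-s}\nu(dt)\nu(dt')$. Let $\nu_R(dt)=a_R^{-1}\ind_{\Sep_t}dt$ on $[0,1]$. Its expected mass is $1$. By stationarity and Proposition \ref{prop:second}, there is a constant $M$ with
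\[
\EE\big[\nu_R([0,1])^2\big]\le\EE I(\nu_R)\le M.
\]
By the Paley--Zygmund and Markov inequalities, with probability at least $1/(8M)$ we have both $\nu_R([0,1])\ge1/2$ and $I(\nu_R)\le8M^2$.

Call a compact set \emph{large} if it supports a probability measure $\nu$ with $I(\nu)\le32M^2$. For $r\ge r_0$, let $Z_r$ be the closure of the set of $t\in[0,1]$ at which $\eta^0_r$ and $\eta^y_r$ are disjoint in $F_t$. Define $Z_r^R$ in the same way from $F^R_t$. For $R\ge2r$, the measure $\nu_R$ is supported on $Z^R_r$, so this set is large with probability at least $1/(8M)$. By Lemma \ref{lem:TV}, the same holds for $Z_r$.

The sets $Z_r$ decrease in $r$. So, with probability at least $1/(8M)$, all of them are large. On this event, $Z=\bigcap_rZ_r$ is large too, by weak compactness and the lower semicontinuity of $I$. Frostman's energy criterion then gives $\dim Z\ge s$.

If $t\in Z$ is not one of the countably many arrival times, then each restriction $F_\cdot|_{B_r}$ is constant near $t$. So $\gamma^0_t$ and $\gamma^y_t$ are disjoint, and $t\in\scD$. Thus $\dim\scD\ge s$ with positive probability. Now $\dim\scD$ is invariant under the time shifts of $\cI$, which are ergodic, and so it is almost surely constant. Letting $s\uparrow1-\alpha$ gives $\dim\scD\ge1-\alpha$ almost surely.
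\end{proof}

\begin{proof}[Proof of the upper bound]
Only $d=3$ needs an argument. If $F_t$ is disconnected, then some two neighbours lie in different trees. By the symmetries, it suffices to fix a neighbour $v$ of $0$ and bound the dimension of $\{t\in[0,1]:0\not\sim v\text{ in }F_t\}$. Fix $\eps\in(0,\alpha)$.

For $r\ge2$, let $b(r)$ be the probability that $\eta^0_r$ and $\eta^v_r$ are disjoint in the USF, and put $b(r)=1$ for $r<2$. On this event, one of the paths $\gamma^0,\gamma^v$ leaves $B_r$ before it meets the other. Run Wilson's algorithm with that path sampled second. Its generating walk must then reach $B_r^c$ without hitting the first path. By Proposition \ref{prop:shi}(1),(3), we get $b(r)\le Cr^{-\alpha+\eps}$.

For $\delta\in(0,1)$, let $\rho$ be the distance from $0$ to $\cV[0,\delta)$. It is independent of $F_\delta$, and $\PP(\rho<r)\le\delta\capa(B_r)\le C\delta r$. On $B_\rho$, we have $F_t=F_\delta$ for all $t\in[0,\delta]$. Hence
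\[
\PP(0\not\sim v\text{ in }F_t\text{ for some }t\in[0,\delta])\le\EE b(\rho)\le C\delta^{\alpha-\eps}+C\sum_{j\ge0:\,2^j\le1/\delta}\delta\,2^{j(1-\alpha+\eps)}\le C\delta^{\alpha-\eps},
\]
where we used $\alpha<1$. So the set in question is covered by at most $C\delta^{-1+\alpha-\eps}$ intervals of length $\delta$ in expectation. Letting $\delta\downarrow0$ and then $\eps\downarrow0$ gives $\dim\scD\le1-\alpha=\beta-1$.
\end{proof}

\section{Proof of Theorem \ref{thm:high}}
In this section, $d\ge5$ and $x\ne y$. When $x\sim y$, let $\Pi$ be the vertex set of the path between them in the forest. It is the union of $\gamma^x$ and $\gamma^y$ up to their first common vertex. Let
\[
\Con_N=\{x\sim y,\ |\Pi|\le N\}.
\]
This event is determined by the restriction of the parent map to the $\ell^1$-ball of radius $N$ about $x$. By (P2), the path $\Pi$ of $F_t$ persists throughout $[t-\delta,t]$ unless $\cV[t-\delta,t)$ meets it.

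We will apply this at the largest time $T$ in a compact interval at which a given local event holds. By (P4), this time is attained if there is any such time, and it is a stopping time when time runs backwards. Suppose that the event is contained in $\Con_N$. Since $\capa(\Pi)\le N$, the strong Markov property shows that, conditionally on the arrivals in $[T,\infty)$,
\begin{equation}\label{eq:persist}
\text{the path $\Pi$ of $F_T$ persists throughout $[T-\delta,T]$ with probability at least }e^{-N\delta}.
\end{equation}

\subsection{The first moment bounds}

\begin{lemma}\label{lem:first}
Let $L\ge1$ be an integer, and let $J$ be a closed interval of length $1/L$. Then, uniformly in $x,y$,
\[
\PP(F_t\in\Con_{2L}\setminus\Con_L\text{ for some }t\in J)\le CL^{2-d/2}.
\]
\end{lemma}
\begin{proof}
Sample $\gamma^x,\gamma^y$ by Wilson's algorithm from walks $S^x,S^y$. If $x\sim y$, then there are $i,j$ with $S^x_i=S^y_j$ and $|\Pi|\le i+j+1$. Hence
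\[
\PP(x\sim y,\ |\Pi|>L)\le\sum_{k\ge L}(k+1)p_k(x,y)\le CL^{2-d/2}.
\]
So the expected time spent in $\Con_{2L}\setminus\Con_L$ during $J\cup(J-1/L)$ is at most $CL^{1-d/2}$. On the other hand, given the event in the lemma, this time is at least $1/L$ with probability at least $e^{-2}$, by \eqref{eq:persist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}(2) and of the upper bounds in (1)]
For each power of two $L$, divide $[0,1]$ into $L$ equal intervals. Let $N_L$ count those containing a time in $\Con_{2L}\setminus\Con_L$. By Lemma \ref{lem:first}, $\EE N_L\le CL^{3-d/2}$. Since $|\Pi|>|x-y|$, the intervals counted with $L\ge|x-y|/2$ cover all times in $[0,1]$ at which $x\sim y$.

If $d\ge7$, it follows that $\PP(x\sim y\text{ at some time in }[0,1])\le C|x-y|^{3-d/2}$. Take $k$ vertices and let their mutual distances tend to infinity. We find that, almost surely, $F_t$ has at least $k$ components for all $t\in[0,1]$. As $k$ is arbitrary, stationarity gives (2).

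If $d\in\{5,6\}$ and $s>3-d/2$, then these intervals cover $\scC\cap[0,1]$, and
\[
\EE\sum_{L\ge|x-y|/2}N_LL^{-s}\le C|x-y|^{3-d/2-s}\longrightarrow0\quad\text{as }|x-y|\to\infty.
\]
Hence $\dim\scC\le3-d/2$.
\end{proof}

\subsection{The rate at which two trees merge}
Define
\[
\lambda_N(F)=Q(W:\ W\odot F\in\Con_N).
\]
If $F\notin\Con_N$, this is the rate at which the chain in (P4) jumps into $\Con_N$. If $F\in\Con_N$, then $\lambda_N(F)=\infty$, because the trajectories avoiding $\Pi$ have infinite mass.

\begin{lemma}\label{lem:hazard}
For $h,\Lambda>0$, we have $\PP(F_t\notin\Con_N\text{ for all }t\in[0,h])\le2\PP(\lambda_N(F_0)<\Lambda)+e^{-h\Lambda/2}$.
\end{lemma}
\begin{proof}
Let $E$ be the event on the left. For the finite chain in (P4), the indicator of not yet having entered $\Con_N$, multiplied by the exponential of the integrated entrance rate, is a martingale. Hence $\EE[\ind_E\exp(\int_0^h\lambda_N(F_t)dt)]\le1$. By stationarity and Markov's inequality, with probability at least $1-2\PP(\lambda_N(F_0)<\Lambda)$ we have $\lambda_N(F_t)\ge\Lambda$ on at least half of $[0,h]$. The claim follows.
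\end{proof}

\begin{proposition}\label{prop:rate}
Fix $x\ne y$.
\begin{enumerate}
\item If $d\in\{5,6\}$, then $\lambda_N(F_0)\to\infty$ almost surely.
\item If $d=5$ and $\eps\in(0,1/2)$, then $\PP(\lambda_N(F_0)\ge N^{1/2-\eps})\to1$.
\end{enumerate}
\end{proposition}

The proof uses cut times, as in Lawler's analysis of high-dimensional loop-erased walk \cite{Law80}. An index $i$ is a \emph{cut time} of a two-sided walk $S$ if $S(-\infty,i]\cap S(i,\infty)=\emptyset$. For $d\ge5$, this has positive probability \cite{Law80,Law91}. Call $i$ \emph{good} if it is a cut time and $\sum_{j\in\ZZ}G(S_i,S_j)\le M$. The last sum has finite mean, so we can fix $M$ such that $\kappa:=\PP(0\text{ is good})>0$. By the ergodic theorem, good times almost surely have density $\kappa$ in both directions.

If $i\ge0$ is a cut time, then $\LE(S[0,i])$ is an initial segment of $\LE(S[0,\infty))$ which ends at $S_i$. The positions at good times are distinct, and any finite set of them is $M$-sparse.

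We also need a deterministic observation. Suppose that a trajectory $W$ and steps $m<k$ satisfy
\begin{equation}\label{eq:cut}
W(-\infty,m]\cap W(m,k]=\emptyset.
\end{equation}
A vertex first visited at step $j\in(m,k]$ has parent $W_{j-1}$. This parent is either $W_m$, or is itself first visited in $(m,j)$. So the first-entry path from any vertex of $W(m,k]$ stays in $W[m,k]$ until it reaches $W_m$.

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Sample $\gamma^x,\gamma^y$ from independent walks $S^x,S^y$, and extend these to two-sided walks independently. If $S^y[0,\infty)$ hits $\gamma^x$, then $\lambda_N(F_0)=\infty$ for all large $N$. We may therefore work on the complementary event, where $\gamma^x=\LE(S^x[0,\infty))$ and $\gamma^y=\LE(S^y[0,\infty))$. Put
\[
X_L=\sum_{0\le i,j\le L}\ind\{i\text{ is good for }S^x,\ j\text{ is good for }S^y\}\,G(S^x_i,S^y_j).
\]
Let $A^x_L$ be the initial segment of $\gamma^x$ ending at the position of the last good time in $[0,L]$, and define $A^y_L$ likewise. These exist for all large $L$, and each has at most $L+1$ vertices. By Lemma \ref{lem:cap}(1),
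\begin{equation}\label{eq:both}
Q(W\text{ hits both }A^x_L\text{ and }A^y_L)\ge M^{-2}X_L.
\end{equation}

(1) By \eqref{eq:Q}, $Q$-almost every trajectory has cut times arbitrarily far in the past. Suppose that such a $W$ hits both $\gamma^x$ and $\gamma^y$. In $W\odot F_0$, each of the two paths enters $W$ and then follows first-entry parents. By the observation after \eqref{eq:cut}, they meet. Monotone convergence and \eqref{eq:both} now give $\lim_N\lambda_N(F_0)\ge M^{-2}\lim_LX_L$.

Almost surely, for all large $k$, each walk has at least $\kappa2^k/4$ good times in $(2^{k-1},2^k]$. By the law of the iterated logarithm, each also stays within distance $C(2^k\log k)^{1/2}$ of the origin during $[0,2^k]$. Hence the $k$th dyadic block contributes at least $c4^k(2^k\log k)^{1-d/2}$ to $\lim_LX_L$. For $d\le6$, the sum of these terms diverges.

(2) Put $L=\lfloor N^{1-\eps}\rfloor$, $n=\lfloor N/4\rfloor$ and $A=A^x_L\cup A^y_L$. Index the trajectories hitting $A$ as in \eqref{eq:Q} with $K=A$. Call $W$ \emph{tame} if
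\begin{enumerate}
\item[(a)] $S^+$ does not visit $A$ after step $n$;
\item[(b)] $S^-[n,\infty)\cap S^+[0,n]=\emptyset$;
\item[(c)] $S^-[0,i)\cap S^-[i,\infty)=\emptyset$ for some $i\in[n,2n]$.
\end{enumerate}
A tame trajectory satisfies \eqref{eq:cut} with $m=-i$ and $k=n$, and all its visits to $A$ occur during $[0,n]$. If it hits both $A^x_L$ and $A^y_L$, then $x$ and $y$ are joined in $W\odot F_0$ by a path contained in $A\cup W[-2n,n]$. This set has at most $2L+3n+3\le N$ vertices when $N$ is large.

It remains to bound the mass of the trajectories in \eqref{eq:both} which are not tame. By \eqref{eq:Q}, we may bound $Q$ by $\sum_{a\in A}P_a\otimes P_a$. The bound $p_k\le Ck^{-5/2}$ shows that (a) fails with mass at most $CL^2n^{-3/2}$, and that (b) fails with mass at most $CLn^{-1/2}$. Both are $o(L^{1/2})$, since $n/L\to\infty$.

Condition (c) fails with a probability $q(n)$ which tends to $0$, because cut times have positive density. It involves only $S^-$, while $S^+$ must hit whichever of $A^x_L,A^y_L$ does not contain its starting point. So the mass lost through (c) is at most $2q(n)Y_L$, where
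\[
Y_L=\sum_{0\le i,j\le L}G(S^x_i,S^y_j),\qquad\EE Y_L\le C\sum_{0\le i,j\le L}(1+i+j)^{-3/2}\le CL^{1/2}.
\]
Altogether, $\lambda_N(F_0)\ge M^{-2}X_L-\xi_L$, where $\xi_L/L^{1/2}\to0$ in probability.

Finally, with probability tending to $1$, each walk has at least $\kappa L/2$ good times in $[0,L]$. The maximal displacements up to time $L$, divided by $L^{1/2}$, are tight. Since $G(u,v)\ge c(1+|u-v|)^{-3}$, the ratio $L^{1/2}/X_L$ is tight as $L\to\infty$. Thus, with probability tending to $1$, we have $\lambda_N(F_0)\ge L^{1/2}/\log L\ge N^{1/2-\eps}$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:high}}
The lower bound for $d=5$ uses the following deterministic lemma. It is a simple case of the mass transference principle and its large intersection form \cite{BV06,Dur08}, and we include the proof.

\begin{lemma}\label{lem:transfer}
Let $\theta\in(0,1)$ and $U_1,U_2,\ldots\subseteq\RR$. Suppose that, for each $k$ and almost every $t$, there are arbitrarily small $\delta>0$ for which $U_k\cap[t-\delta^\theta,t+\delta^\theta]$ contains a closed interval of length $\delta$. Then $\dim\bigcap_kU_k\ge\theta$.
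\end{lemma}
\begin{proof}
Fix $s\in(0,\theta)$. We construct nested finite families of closed intervals $J$ with masses $m(J)\le|J|^s$, starting from $[0,1]$ with mass $1$. Let $J$ belong to generation $k-1$. By Vitali's covering theorem, there are finitely many disjoint intervals $V_i=[t_i-2\delta_i^\theta,t_i+2\delta_i^\theta]\subseteq J$, of total length at least $|J|/2$, such that the middle half of $V_i$ contains a closed interval $J_i\subseteq U_k$ of length $\delta_i$. The $\delta_i$ can be taken as small as we wish. Make the $J_i$ the children of $J$, and divide $m(J)$ among them in proportion to $|V_i|$. Then $m(J_i)\le2m(J)|V_i|/|J|$, which is at most $\delta_i^s$ if the $\delta_i$ are small enough.

This defines a non-atomic probability measure $m$ supported in $\bigcap_kU_k$. Let $I$ be an interval with $m(I)>0$, and let $J$ be the last interval of the construction containing $I\cap\operatorname{supp}m$. Then $I$ meets at least two children of $J$, so $|I\cap V_i|\ge|V_i|/4$ for each child $J_i$ that it meets. Hence
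\[
m(I)\le8m(J)\frac{|I\cap J|}{|J|}\le8|J|^s\Big(\frac{|I\cap J|}{|J|}\Big)^s\le8|I|^s.
\]
The mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorem \ref{thm:high}(1)]
Let $U_{xy}$ be the interior of $\{t:x\sim y\text{ in }F_t\}$, so that $\bigcap_{x\ne y}U_{xy}\subseteq\scC$.

Let $d\in\{5,6\}$. In Lemma \ref{lem:hazard}, let $N\to\infty$ and then $\Lambda\to\infty$, using Proposition \ref{prop:rate}(1). By stationarity, almost surely every interval with rational endpoints contains a time $t$ at which $x\sim y$. The finite path $\Pi$ at such a time persists on some interval $[t-\delta,t]$. So each $U_{xy}$ is open and dense. By Baire's theorem, their countable intersection is a dense $G_\delta$ set.

Now let $d=5$ and $\theta\in(0,1/2)$. Choose $\eps>0$ with $\theta(1+\eps)\le1/2-2\eps$, and put
\[
h=N^{-1/2+2\eps},\qquad\Lambda=N^{1/2-\eps},\qquad\delta=N^{-1-\eps}.
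\]
By Lemma \ref{lem:hazard} and Proposition \ref{prop:rate}(2), with probability tending to $1$ there is a time in $[0,h]$ at which $\Con_N$ holds. By \eqref{eq:persist}, with probability tending to $1$, the connection at the largest such time $T$ persists on $[T-3\delta,T]$. For large $N$, we have $3\delta\le h\le\delta^\theta$. Hence, with probability tending to $1$, the set $U_{xy}\cap[-\delta^\theta,\delta^\theta]$ contains a closed interval of length $\delta$.

This therefore happens for infinitely many $N$ almost surely. By stationarity and Fubini's theorem, the countable family $(U_{xy})$ almost surely satisfies the hypothesis of Lemma \ref{lem:transfer}. So $\dim\scC\ge\theta$, and we let $\theta\uparrow1/2$.
\end{proof}

\end{document}
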